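# Dirac inequalities and property (T) for quantum real semisimple Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard $q$-deformation, in the sense of De Commer, of a simple real Lie group of real rank at least two has Kazhdan's property (T) for every $0<q<1$. For complex groups this is a theorem of Arano. Our main tool is a Dirac inequality for an invariant operator built from the braiding. For $U_q(\mathfrak{sl}_2)$, the cubic Dirac operator of Krutov and Pandžić is a function of this operator. We also prove a Howe–Moore theorem, show that equivariant Markov semigroups on quantum symmetric spaces of higher rank have generators with bounded eigenvalues, and compute a spectral gap for quantum $SL(3,\mathbb R)$.

## 1. Introduction

Parthasarathy's Dirac operator [Pa] was designed to construct discrete series, but it is also a test for unitarity. Its square is a difference of Casimir elements, up to a constant, and has a definite sign on unitary modules. The resulting inequality gives vanishing theorems for the cohomology of unitary representations [BW]. Vanishing in degree one amounts to Kazhdan's property (T), which says that the trivial representation is isolated in the unitary dual. Every simple Lie group of real rank at least two has this property; see [Ka, BHV].

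The $q$-deformation of a complex semisimple group is the Drinfeld double of its deformed compact form. Arano [A1, A2] showed that it has property (T) in higher rank. Other proofs were found for $G_2$ by Jones [J] and for $SL(3,\mathbb C)$ by Vaes and Valvekens [VV]. Popa and Vaes [PV] used Arano's work to obtain the first subfactors with property (T) that do not come from groups.

De Commer [DC] extended the construction to all real semisimple groups $G$. The maximal compact subgroup is replaced by Letzter's coideal $U_q(\mathfrak k)$, and the Iwasawa factor $AN$ by the algebra $\mathcal B$ of functions on the compact quantum symmetric space. Together they generate a $C^*$-algebra $C_q^*(G)$. For $SL(2,\mathbb R)$, its representations were classified in [DD] and its reduced version was studied in [GE].

To our knowledge, property (T) has not been established for any of these deformations with $G$ noncompact and not complex. The usual classical proofs pass through subgroups such as $SL(2,\mathbb R)\ltimes\mathbb R^2$, which are not available after deformation. Arano's proof depends on a classification of irreducible modules.

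Our main tool is related to the cubic Dirac operator of Krutov and Pandžić [KP]. That operator is an invariant element of a braided tensor product of $U_q(\mathfrak{sl}_2)$ with a $q$-deformed Clifford algebra. Its square is a polynomial in the Casimir element, and its eigenvalues grow exponentially with the highest weight. We observe that it is a function of the double braiding with the spin module. The double braiding is available in any rank, with an arbitrary module in place of the spin module and with no need for a Clifford algebra. It gives the Dirac inequality
$$\|Q_\kappa(u\otimes v_\lambda)\|\le C\,q^{(\lambda,\,\kappa-\lambda-\operatorname{wt}u)}\|u\|,$$
where $v_\lambda$ is a unit highest weight vector and $Q_\kappa$ is an isotypic projection.

From this inequality we derive our main result, Theorem 6.1: **if $G$ is simple of real rank at least two, then $C_q^*(G)$ has property (T).** The proof is uniform in $G$ and includes the complex case.

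The exponential bound first produces a uniformly bounded commutative semigroup in $\mathcal B$, which replaces the positive chamber of $A$. We show that its matrix coefficients vanish at infinity, adapting the weak limit argument of Howe and Moore [HM]. If property (T) failed, a rescaling like Shalom's [Sh] would give a nonzero harmonic cocycle. We exclude it by comparing the drift of a random walk inside the Weyl chamber with its drift on a wall. For classical groups, the use of decay along walls to prove vanishing of cohomology appears in [BW].

Notation and background are collected in §2. The Dirac inequality is proved in §3 and applied to spherical vectors in §4. We treat decay of matrix coefficients in §5 and property (T) in §6. In §7 we give an explicit inequality for $SL(3,\mathbb R)$, with the calculations placed in the appendix.

## 2. Preliminaries

We fix $0<q<1$ and put $[n]=(q^n-q^{-n})/(q-q^{-1})$. Coproducts are written $\Delta y=y_{(1)}\otimes y_{(2)}$. The counit is $\varepsilon$ and the antipode is $S$.

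### 2.1. The quantum group $U_q(\mathfrak g)$

Let $\mathfrak g$ be complex semisimple, with simple roots $\alpha_i$, $i\in I$, and half sum of positive roots $\rho$. Short roots have square length $2$. The algebra $U_q(\mathfrak g)$ has the usual generators $E_i$, $F_i$ and $K_\gamma$, with $\gamma$ in the root lattice, and $K_i=K_{\alpha_i}$. As in [KP, KS],
$$\Delta E_i=E_i\otimes K_i+1\otimes E_i,\quad \Delta F_i=F_i\otimes1+K_i^{-1}\otimes F_i,\quad E_i^*=F_iK_i,\quad K_\gamma^*=K_\gamma .$$
Then $\Delta E_i^*=E_i^*\otimes K_i+1\otimes E_i^*$, and $S^2$ is conjugation by $K_{2\rho}$.

All $U_q(\mathfrak g)$-modules are finite-dimensional, of type 1, and carry an invariant inner product, linear in the second variable. The simple module $V_\lambda$ has a unit highest weight vector $v_\lambda$. The *depth* of a vector of weight $\lambda-\gamma$ in $V_\lambda$ is the height of $\gamma$. In any module, $Q_\kappa$ is the projection onto the $V_\kappa$-isotypic component.

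The matrix coefficients $c_{\xi,v}(y)=\langle\xi,yv\rangle$ span a Hopf $*$-algebra with a right action of $U_q(\mathfrak g)$. For an orthonormal basis $(e_n)$ we have
$$c_{\xi,v}c_{\xi',v'}=c_{\xi\otimes\xi',v\otimes v'},\quad c_{\xi,v}\triangleleft y=c_{y^*\xi,v},\quad \varepsilon(c_{\xi,v})=\langle\xi,v\rangle,\quad \sum_nc_{e_n,v}^*c_{e_n,v}=\|v\|^2. \tag{1}$$

### 2.2. Quantum symmetric pairs

Let $\mathfrak g_0$ be a noncompact simple real Lie algebra with complexification $\mathfrak g$. Let $G$ be the corresponding real form of the simply connected complex group. The Satake diagram of $\mathfrak g_0$ has a set $X\subset I$ of black nodes and an involution $\tau$. Put $\Theta=-w_X\tau$, where $w_X$ is the longest element of the Weyl group of $X$. Let $\mathfrak a^*$ be the $(-1)$-eigenspace of $\Theta$ in the real span of the roots.

Let $I_1,\dots,I_r$ be the $\tau$-orbits in $I\setminus X$, so that $r$ is the real rank. The orthogonal projection onto $\mathfrak a^*$ kills $\alpha_j$ for $j\in X$, and sends $\alpha_i$, $i\in I_k$, to the simple restricted root $\bar\alpha_k$. The $\bar\alpha_k$ form a basis of $\mathfrak a^*$ with connected Dynkin diagram. Their reflections $s_k$ generate the restricted Weyl group $W$. The longest element of the Weyl group of $X\cup I_k$ acts on $\mathfrak a^*$ as $s_k$.

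Let $U_q(\mathfrak m)$ be generated by the $E_j,F_j$ with $j\in X$ and the $K_\gamma$ with $\Theta\gamma=\gamma$. Letzter's standard $*$-invariant coideal $U_q(\mathfrak k)$ is generated by $U_q(\mathfrak m)$ and elements
$$B_i=E_i+Y_iK_{\alpha_i+\Theta\alpha_i},\qquad i\in I\setminus X. \tag{2}$$
Here $Y_i$ is a polynomial in the $E_j^*$, homogeneous of the negative weight $\Theta\alpha_i$. Its exact form plays no role below. Formula (2) is the one in [Ko], after the change of conventions $E_i\leftrightarrow F_i$, $K_i\leftrightarrow K_i^{-1}$.

For $J\subset\{1,\dots,r\}$ put $I_J=X\cup\bigcup_{k\in J}I_k$. Let $U_q(\mathfrak l_J)$ be generated by all $K_\gamma$ and the $E_j,F_j$ with $j\in I_J$. Let $U_q(\mathfrak k_J)$ be generated by $U_q(\mathfrak m)$ and the $B_i$ with $i\in I_J\setminus X$.

A weight vector is *$J$-highest* if it is killed by all $E_j$, $j\in I_J$. A vector is *$J$-spherical* if $U_q(\mathfrak k_J)$ acts on it by $\varepsilon$. It is *spherical* if this holds for $U_q(\mathfrak k)$. We use two known facts; see [L1, Ko], and [DNTY, DM] for real $q$ and the $*$-structure.

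* **(K1)** Each $U_q(\mathfrak k_J)$ is a $*$-subalgebra, and $\Delta U_q(\mathfrak k_J)\subset U_q(\mathfrak k_J)\otimes U_q(\mathfrak l_J)$.
* **(K2)** The $\lambda$ for which $V_\lambda$ has a nonzero spherical vector are those of the classical Cartan–Helgason theorem. They form a monoid $\Lambda_+=\bigoplus_k\mathbb Z_{\ge0}\mu_k\subset\mathfrak a^*$, where $(\mu_k,\bar\alpha_l)=0$ for $l\ne k$ and $(\mu_k,\bar\alpha_k)\ge1$. The lattice $\Lambda=\bigoplus_k\mathbb Z\mu_k$ is $W$-stable.

The weights occurring in a $J$-spherical vector $w\in V$ lie in $\mathfrak a^*$. By (K1), tensor products of $J$-spherical vectors are $J$-spherical, and
$$S^{-1}(y)w=S^{-1}(y_{(2)})y_{(1)}w=\varepsilon(y)w,\qquad y\in U_q(\mathfrak k_J). \tag{3}$$
Hence $w^*=\langle w,\cdot\rangle$ is $J$-spherical in the dual module $V^*$.

The following is a form of Letzter's Iwasawa decomposition.

**2.3. Lemma.** *Let $\xi$ be $J$-highest and let $w$ be $J$-spherical. If $\langle\xi,w\rangle=0$, then $w\perp U_q(\mathfrak l_J)\xi$. In particular, a simple $U_q(\mathfrak l_J)$-module has at most one $J$-spherical line.*

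*Proof.* It suffices to show that $U_q(\mathfrak l_J)\xi=U_q(\mathfrak k_J)\xi$. The left side is obtained from $\xi$ by applying the $E_j^*$, $j\in I_J$. For $j\in X$ these lie in $U_q(\mathfrak k_J)$. For the other $j$, the element $B_j^*-E_j^*$ raises weights. The equality follows by induction on depth. ∎

### 2.4. The quantum symmetric space

For $\lambda\in\Lambda_+$ fix a unit spherical vector $w_\lambda\in V_\lambda$, and put $\mathcal B_\lambda=\{c_{\xi,w_\lambda}\mid\xi\in V_\lambda\}$. By the remarks above, $\mathcal B=\bigoplus_\lambda\mathcal B_\lambda$ is a $*$-algebra. Its elements that vanish on $U_q(\mathfrak l_J)$ form a $*$-ideal $\mathcal I_J$.

For $b=\sum_\kappa c_{\xi_\kappa,w_\kappa}$ put $\|b\|_1=\sum_\kappa\|\xi_\kappa\|$. By the Cauchy–Schwarz inequality, $\|c_{\xi,w}\|_1\le\|\xi\|\|w\|$ for a spherical vector $w$ in any module. So this norm is submultiplicative.

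Lemma 2.3 allows us to set
$$a_\lambda=|\langle v_\lambda,w_\lambda\rangle|^2>0,\qquad x_\lambda=\frac{c_{v_\lambda,w_\lambda}}{\langle v_\lambda,w_\lambda\rangle},\qquad z_\lambda=c_{w_\lambda,w_\lambda}.$$
Put $x_\kappa=0$ for $\kappa\notin\Lambda_+$. If $\xi$ is a highest weight vector of weight $\kappa$ in any module and $w$ is spherical, then
$$c_{\xi,w}=\langle\xi,w\rangle x_\kappa. \tag{4}$$
In particular $x_\beta x_\lambda=x_{\beta+\lambda}$ for $\beta,\lambda\in\Lambda_+$. We also have
$$z_\beta z_\lambda=\sum_\kappa m_{\beta\lambda}^\kappa z_\kappa,\qquad m^\kappa_{\beta\lambda}=\|Q_\kappa(w_\beta\otimes w_\lambda)\|^2 .$$
Thus the $z_\lambda$ span an algebra $\mathcal Z$, and $\kappa\mapsto m^\kappa_{\beta\lambda}$ is a probability distribution on $\Lambda_+$.

By (K1), the map $w_\beta^*\otimes1\colon V_\beta\otimes V_\lambda\to V_\lambda$ commutes with $U_q(\mathfrak k)$. It therefore sends $Q_\kappa(w_\beta\otimes w_\lambda)$ to $m^\kappa_{\beta\lambda}w_\lambda$. This gives the first of the formulas
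$$m^\kappa_{\beta\lambda}=\frac{\langle Q_\kappa(w_\beta\otimes v_\lambda),\,w_\beta\otimes w_\lambda\rangle}{\langle v_\lambda,w_\lambda\rangle},\qquad m^{\beta+\lambda}_{\beta\lambda}=\frac{a_\beta a_\lambda}{a_{\beta+\lambda}}. \tag{5}$$
The second follows by pairing $w_\beta\otimes w_\lambda$ with $v_\beta\otimes v_\lambda$.

### 2.5. The quantum real group

We recall the construction of [DC], with left and right interchanged. The smash product of $U_q(\mathfrak g)$ and $\mathcal B$ is the $*$-algebra they generate subject to
$$b\,y=y_{(1)}(b\triangleleft y_{(2)}). \tag{6}$$
The *double* $\mathcal D$ is its $*$-subalgebra $U_q(\mathfrak k)\mathcal B$.

Call a simple $U_q(\mathfrak k)$-module *admissible* if it occurs in a $U_q(\mathfrak g)$-module. A *unitary representation* consists of a Hilbert sum $\mathcal H$ of admissible modules and an extension of the $U_q(\mathfrak k)$-action to a $*$-action of $\mathcal D$ on $\mathcal H_{\rm fin}$. Here $\mathcal H_{\rm fin}$ is the algebraic sum of the isotypic components. By (1), each $b\in\mathcal B$ acts with norm at most $\|b\|_1$. The *trivial representation* is $\mathbb C$, with both algebras acting by their counits. We call a vector of $\mathcal H$ *$J$-spherical* if all its isotypic components are.

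The algebra $C_q^*(G)$ is the closed span, in the universal unitary representation, of the products $b\,e$. Here $b\in\mathcal B$, and $e$ lies in the matrix algebra of one admissible module. *Property (T)* means that the trivial representation is isolated in the spectrum of $C_q^*(G)$.

Let $\zeta'\in\mathcal H_{\rm fin}$ be $J$-spherical. By (6) and (K1), $\langle\zeta',by\zeta\rangle=\langle\zeta',(b\triangleleft y)\zeta\rangle$ for $y\in U_q(\mathfrak k_J)$. Hence the map
$$\theta\colon\mathcal H_{\rm fin}\to V_\lambda,\qquad\langle\xi,\theta(\zeta)\rangle=\langle\zeta',c_{\xi,w_\lambda}\zeta\rangle, \tag{7}$$
commutes with $U_q(\mathfrak k_J)$.

Let $p\in C_q^*(G)$ be the projection onto the spherical vectors, and put $\Phi_\lambda=pz_\lambda p$. Taking $J=\{1,\dots,r\}$ in (7), we get
$$pz_\lambda=\Phi_\lambda,\qquad pbp=\varepsilon(b)\Phi_\lambda\quad(b\in\mathcal B_\lambda). \tag{8}$$
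So $z_\lambda\mapsto\Phi_\lambda$ is a homomorphism from $\mathcal Z$ onto a dense subalgebra of $pC_q^*(G)p$.

Finally, $\mathcal B$ is a $\mathcal D$-module, with $\mathcal B$ acting by left multiplication and $y\cdot b=b\triangleleft S^{-1}(y)$. For a spherical vector $\zeta$, the map $b\mapsto b\zeta$ is $\mathcal D$-linear. By (3), $\mathcal B^+=\mathcal B\cap\ker\varepsilon$ is a submodule. An invariant positive semidefinite form on $\mathcal B$ or on $\mathcal B^+$ gives a unitary representation by completion.

## 3. The Dirac operator of a pair of modules

### 3.1. Definition and square

Let $\sigma_{V,U}\colon V\otimes U\to U\otimes V$ be the braiding, and put $\operatorname{cas}(\lambda)=(\lambda,\lambda+2\rho)$. We recall three properties from [KS, Ch. 8 and 10].

* The adjoint of $\sigma_{V,U}$ is $\sigma_{U,V}$.
* If $u$ has weight $\gamma$, then $\sigma(v_\lambda\otimes u)=q^{(\lambda,\gamma)}u\otimes v_\lambda$.
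* On a copy of $V_\kappa$ in $V_\beta\otimes V_\lambda$, the double braiding is the scalar $q^{\operatorname{cas}(\kappa)-\operatorname{cas}(\beta)-\operatorname{cas}(\lambda)}$.

On $(U\otimes V)\oplus(V\otimes U)$ consider
$$D=\begin{pmatrix}0&\sigma_{U,V}^{-1}\\ \sigma_{V,U}^{-1}&0\end{pmatrix}.$$
This operator is odd, self-adjoint and invariant. Its phase is the normalised braiding used in [KP]. For $U=V_\beta$ and $V=V_\lambda$ it satisfies the Parthasarathy-type formula
$$D^2=\sum_\kappa q^{\operatorname{cas}(\beta)+\operatorname{cas}(\lambda)-\operatorname{cas}(\kappa)}Q_\kappa. \tag{9}$$

**3.2. Remark.** Let $\mathfrak g=\mathfrak{sl}_2$, let $V$ be simple of dimension $n+1$, and let $U$ be the spin module $S_-$ of [KP]. On the two summands of $V\otimes U$, the operator $qD^{-2}$ has eigenvalues $q^{\pm(n+1)}$. By [KP, §5.2], the cubic Dirac operator $D_q$ has eigenvalues $\pm\frac t{2c}[n+1]$ on the same summands, where $t$ and $c$ are the constants of that paper. Therefore, with $C$ the quantum Casimir element,
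$$D_q=\frac{t}{c(q-q^{-1})}\Big(qD^{-2}-\tfrac12(q-q^{-1})^2C\Big).$$
This accounts for the Casimir term in the definition of $D_q$.

**3.3. Proposition** (Dirac inequality). *For each module $U$ there is a constant $C_U$ such that*
$$\|Q_\kappa(u\otimes v_\lambda)\|\le C_U\,q^{(\lambda,\,\kappa-\lambda-\gamma)}\|u\|$$
*for all dominant $\lambda,\kappa$ and all $u\in U$ of weight $\gamma$.*

*Proof.* We may take $U=V_\beta$. Since $D(u\otimes v_\lambda)=q^{-(\lambda,\gamma)}v_\lambda\otimes u$, formula (9) gives
$$\sum_\kappa q^{\operatorname{cas}(\beta)+\operatorname{cas}(\lambda)-\operatorname{cas}(\kappa)}\|Q_\kappa(u\otimes v_\lambda)\|^2=q^{-2(\lambda,\gamma)}\|u\|^2.$$
Only $\kappa=\lambda+\gamma'$ with $\gamma'$ a weight of $U$ can occur. For these, $\operatorname{cas}(\kappa)-\operatorname{cas}(\lambda)=2(\lambda,\gamma')+\operatorname{cas}(\gamma')$. Keeping one term of the sum proves the claim. ∎

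Let $J$ be a proper subset of $\{1,\dots,r\}$. We say that *$\lambda\to\infty$ along $J$* if $\lambda=\sum_{k\notin J}n_k\mu_k$ and every $n_k$ tends to infinity.

**3.4. Corollary.** *Let $u\in U$ lie in the $U_q(\mathfrak l_J)$-isotypic component of highest weight $\gamma$. Then $(1-Q_{\lambda+\gamma})(u\otimes v_\lambda)$ tends to zero in norm as $\lambda\to\infty$ along $J$.*

*Proof.* The map $u\mapsto Q_\kappa(u\otimes v_\lambda)$ commutes with $E_j,F_j,K_j$ for $j\in I_J$. By Schur's lemma we may assume that $u$ is $J$-highest.

Suppose that $\kappa\ne\lambda+\gamma$ and $Q_\kappa(u\otimes v_\lambda)\ne0$. Then $V_\kappa$ contains a $J$-highest vector of weight $\lambda+\gamma$. This vector is not in the simple $U_q(\mathfrak l_J)$-module generated by $v_\kappa$. So $\kappa-\lambda-\gamma$ is a sum of simple roots involving some $\alpha_i$ with $i\notin I_J$. Hence $(\lambda,\kappa-\lambda-\gamma)\ge\min_{k\notin J}n_k$, and Proposition 3.3 applies. ∎

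We need one more estimate, which also comes from a Casimir element.

**3.5. Lemma.** *For every $N$ there is a constant $C_N$, independent of $\lambda$, with the following property. If $v\in V_\lambda$ is a weight vector of depth at most $N$, then $\|E_iv\|,\|E_i^*v\|\le C_N\|v\|$. If the depth is positive, then also $\|v\|\le C_N\sum_i\|E_iv\|$.*

*Proof.* Put $q_i=q^{(\alpha_i,\alpha_i)/2}$. At position $t$ in an $\alpha_i$-string of highest weight $n$, the operator $E_i^*E_i$ acts by
$$q_i^{n-2t+2}[t]_{q_i}[n-t+1]_{q_i}\le q_i^{3-2t}(1-q_i^2)^{-2}.$$
This gives the upper bounds.

For the lower bound we use the quantum Casimir operator $\Omega$ of [Lu, §6.1]. On vectors of bounded depth it has the form $1+\sum_iA_iE_i$, where the $A_i$ are polynomials in the $E_j$ and $F_jK_j=E_j^*$, independent of $\lambda$. On the weight space of weight $\nu\ne\lambda$ it acts by $q^{\operatorname{cas}(\lambda)-\operatorname{cas}(\nu)}\le q^2$. Thus $(1-q^2)\|v\|\le\sum_i\|A_iE_iv\|$, and the upper bounds finish the proof. ∎

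## 4. Asymptotics of spherical vectors

**4.1. Theorem.** *We have $\inf_{\lambda\in\Lambda_+}a_\lambda>0$. Consequently $\|x_\lambda\|_1$ and $\|x_\lambda\triangleleft E_i\|_1$ are bounded in $\lambda$.*

*Proof.* Let $w^\gamma$ be the component of $w_\lambda$ of weight $\lambda-\gamma$. It is killed by $E_j$ for $j\in X$. For $i\notin X$, the equation $B_iw_\lambda=0$ gives
$$E_iw^\gamma=-Y_iw^{\gamma-\alpha_i+\Theta\alpha_i}.$$
By Lemma 3.5 and induction on depth, the components of depth at most $N$ have norm at most $C_N'a_\lambda^{1/2}$, with $C'_N$ independent of $\lambda$.

Fix $\mu=\mu_k$, and apply (5) with $\beta=\mu$, $\lambda=n\mu$ and $\kappa=(n+1)\mu$. Write $w_\mu=\langle v_\mu,w_\mu\rangle v_\mu+u$ inside $Q_\kappa(w_\mu\otimes v_\lambda)$. The first summand contributes $a_\mu$ to $m_{\mu\lambda}^\kappa$.

Every weight $\gamma\ne\mu$ of $V_\mu$ satisfies $(\mu,\mu-\gamma)\ge1$. So Proposition 3.3 gives $\|Q_\kappa(u\otimes v_\lambda)\|=O(q^n)$. For reasons of weight, this vector pairs only with components of $w_\lambda$ of depth bounded independently of $n$. By the first paragraph, its contribution to $m_{\mu\lambda}^\kappa$ is $O(q^n)$. Comparing the two formulas in (5), we obtain
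$$a_{n\mu}/a_{(n+1)\mu}=1+O(q^n).$$
Hence $\inf_na_{n\mu}>0$.

By (5) we also have $a_{\beta+\lambda}\ge a_\beta a_\lambda$, which gives the bound on all of $\Lambda_+$. The last assertion follows from $\|x_\lambda\|_1=a_\lambda^{-1/2}$ and Lemma 3.5. ∎

Let $\pi_\beta^J(\gamma)$ be the squared norm of the component of $w_\beta$ in the $U_q(\mathfrak l_J)$-isotypic component of highest weight $\gamma$. Since $w_\beta$ is $U_q(\mathfrak m)$-invariant, $\pi_\beta=\pi_\beta^\emptyset$ is simply the distribution of the weights in $w_\beta$.

**4.2. Proposition.** *As $\lambda\to\infty$ along $J$, we have $m_{\beta\lambda}^{\lambda+\gamma}\to\pi_\beta^J(\gamma)$. In particular, $\pi_\beta^J$ is supported in $\Lambda$.*

*Proof.* Let $u$ be the component of $w_\beta$ in question. By Corollary 3.4, $Q_{\lambda+\gamma}(w_\beta\otimes v_\lambda)-u\otimes v_\lambda\to0$. Substitute this in (5) and use Theorem 4.1. ∎

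The next symmetry is due to Letzter [L2]. We include a short proof in our normalisation.

**4.3. Lemma.** *The function $\gamma\mapsto q^{(\rho,\gamma)}\pi_\beta(\gamma)$ is $W$-invariant.*

*Proof.* Fix $k$ and put $J=\{k\}$. The vector $w_\beta$ is a sum of $J$-spherical vectors lying in mutually orthogonal simple $U_q(\mathfrak l_J)$-modules. Let $w\ne0$ be one of them, in a module $N$ of highest weight $\kappa$. Let $\pi(\gamma)$ be the squared norm of its component of weight $\gamma$. By Lemma 2.3, $\kappa\in\mathfrak a^*$, and $\pi$ is supported on $\kappa+\mathbb R\bar\alpha_k$.

The lowest weight of $N$ is $s_k\kappa$. The weight $\chi=\kappa+s_k\kappa\in\mathfrak a^*$ is orthogonal to all $\alpha_j$, $j\in I_J$. It defines a one-dimensional module $\mathbb C_\chi$ whose vectors are $J$-spherical, and $N\cong N^*\otimes\mathbb C_\chi$. By Lemma 2.3, this isomorphism sends $w$ to a multiple of $w^*\otimes1$.

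The invariant norm on $N^*$ is given by $\|v^*\|^2=\langle v,K_{2\rho}v\rangle$. Hence $\pi(\chi-\gamma)$ is a constant multiple of $q^{2(\rho,\gamma)}\pi(\gamma)$. On the support of $\pi$ we have $\chi-\gamma=s_k\gamma$. So $s_k$ multiplies the function $q^{(\rho,\gamma)}\pi(\gamma)$ by a positive constant. This constant is $1$, because $s_k^2=1$. ∎

Define the *drifts* $d^J(\beta)=\sum_\gamma\pi_\beta^J(\gamma)\gamma$ and $d(\beta)=d^\emptyset(\beta)$.

**4.4. Proposition.**

1. *The algebra $\mathcal Z$ is commutative and is generated by $z_{\mu_1},\dots,z_{\mu_r}$.*
2. *The vectors $d(\beta)$, $\beta\in\Lambda_+$, span $\mathfrak a^*$.*
3. *The difference $d^{\{k\}}(\mu_k)-d(\mu_k)$ is a nonzero multiple of $\bar\alpha_k$.*

*Proof.* Put $f_\beta=\sum_\gamma q^{(\rho,\gamma)}\pi_\beta(\gamma)e^\gamma$. It lies in $\mathbb C[\Lambda]^W$ by Proposition 4.2 and Lemma 4.3. Weights add in tensor products, so $z_\beta\mapsto f_\beta$ is a homomorphism. The highest term of $f_\beta$ is a nonzero multiple of $e^\beta$. By triangularity, both the $f_\beta$ and the monomials in the $f_{\mu_k}$ are bases of $\mathbb C[\Lambda]^W$. This proves part 1.

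Suppose that a linear form $\ell$ kills every $d(\beta)$. Then the functional $e^\gamma\mapsto\ell(\gamma)q^{-(\rho,\gamma)}$ kills every $f_\beta$, hence every orbit sum. Thus
$$\sum_{\gamma\in W\mu_k}\ell(\gamma)q^{-n(\rho,\gamma)}=0\qquad\text{for all }n\ge1 .$$
The exponential with $\gamma=\mu_k$ grows strictly faster than the others, so $\ell(\mu_k)=0$ for each $k$. This proves part 2.

For part 3, decompose $w_{\mu_k}$ according to its $U_q(\mathfrak l_{\{k\}})$-highest weight $\gamma$ and its weight $\gamma'$. The difference of the drifts is the mean of $\gamma-\gamma'$, and each $\gamma-\gamma'$ is a nonnegative multiple of $\bar\alpha_k$. By Lemma 4.3, the pair $(\gamma,\gamma')=(\mu_k,s_k\mu_k)$ has positive probability. ∎

The last estimate of this section replaces the contraction of $N$ by $A$ in Mautner's lemma.

**4.5. Lemma.** *Let $b\in\mathcal I_J$ and $i\notin I_J$. As $\lambda\to\infty$ along $J$,*
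$$\|bx_\lambda\|_1\to0,\qquad\|b\,(x_\lambda\triangleleft E_i)\|_1\to0 .$$

*Proof.* Write $b=c_{\xi,w}$ with $w$ spherical in a module $U$. Then $\xi$ lies in the $U_q(\mathfrak l_J)$-submodule $(U_q(\mathfrak l_J)w)^\perp$. By linearity, we may assume that $b=c_{u,w}\triangleleft y$. Here $u\perp w$ is $J$-highest of some weight $\gamma$, and $y$ is a monomial in the $E_j$, $j\in I_J$. For these $j$ we have $x_\lambda\triangleleft E_j=0$ and $x_\lambda\triangleleft K_j=x_\lambda$. So $bx_\lambda=(c_{u,w}x_\lambda)\triangleleft y$.

The vector $\xi'=Q_{\lambda+\gamma}(u\otimes v_\lambda)$ is zero or a highest weight vector. By Corollary 3.4, $\xi'-u\otimes v_\lambda\to0$, and hence $\langle\xi',w\otimes w_\lambda\rangle\to0$. Now (4) and Theorem 4.1 give $\|c_{u,w}x_\lambda\|_1\to0$.

In the expansion $c_{u,w}x_\lambda=\sum_\kappa c_{\xi_\kappa,w_\kappa}$, the vectors $\xi_\kappa$ have weight $\lambda+\gamma$, and $\kappa-\lambda$ is a weight of $U$. So their depth is bounded. By Lemma 3.5, the norm still tends to zero after applying $y$ or $yE_i$. This proves the first limit. The second follows from
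$$b\,(x_\lambda\triangleleft E_i)=(bx_\lambda)\triangleleft E_i-q^{(\lambda,\alpha_i)}(b\triangleleft E_i)x_\lambda.\qquad∎$$

## 5. Decay of matrix coefficients

Let $\mathcal H$ be a unitary representation, and let $\mathcal H^{\mathfrak m}$ be its closed subspace of $\emptyset$-spherical vectors. The operators $x_\lambda$ are uniformly bounded by Theorem 4.1. They and their adjoints commute with $U_q(\mathfrak m)$, so they preserve $\mathcal H^{\mathfrak m}$.

In the smash product, $x_\lambda E_j^*=q^{(\lambda,\alpha_j)}E_j^*x_\lambda$. Together with (2) and (6), this gives
$$x_\lambda B_i=q^{(\lambda,\alpha_i)}B_ix_\lambda+x_\lambda\triangleleft E_i. \tag{10}$$

Put $\nu_k=\mu_k+s_k\mu_k$. This is an element of $\Lambda_+$. Its $\mu_l$-coordinate is positive exactly when $\bar\alpha_l$ is a neighbour of $\bar\alpha_k$. The difference $\delta_k=2\mu_k-\nu_k$ is a positive multiple of $\bar\alpha_k$.

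**5.1. Lemma.** *Suppose that $\lambda_n\to\infty$ along $J$ and that $x_{\lambda_n}\to T$ in the weak operator topology. Let $k\notin J$. Then:*

1. *$T$ commutes with $\mathcal B$, and $\mathcal I_JT=0$;*
2. *the vectors in $T^*\mathcal H^{\mathfrak m}$ are $\{k\}$-spherical;*
3. *$Tx_{2\mu_k}=Tx_{\nu_k}$ on $\mathcal H^{\mathfrak m}$.*

*Proof.* 1) Let $\Pi$ be the projection onto the joint kernel of $\mathcal I_J$. It commutes with $\mathcal B$. Lemma 4.5 gives $\mathcal I_JT=0$, so $T=\Pi T$ is the weak limit of $\Pi x_{\lambda_n}$. The restriction of $x_{\lambda_n}$ to $U_q(\mathfrak l_J)$ is a character $\chi$ with $\chi(E_j)=\chi(F_j)=0$ and $\chi(K_j)=1$ for $j\in I_J$. It satisfies $(\chi\otimes\mathrm{id})\Delta=(\mathrm{id}\otimes\chi)\Delta$, as one checks on generators. So $x_{\lambda_n}$ is central modulo $\mathcal I_J$, and $T$ commutes with $\mathcal B$.

2) Let $i\in I_k$ and $y_n=x_{\lambda_n}\triangleleft E_i$. The vector $E_i^*v_{\lambda_n}$ is $J$-highest. It is orthogonal to $w_{\lambda_n}$, because $E_iw_{\lambda_n}=-Y_iw_{\lambda_n}$ has no component of highest weight. By Lemma 2.3, $y_n\in\mathcal I_J$, so $\Pi y_n=0$.

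The sequence $y_n$ is bounded, and $\mathcal I_J\mathcal H$ spans a dense subspace of $(1-\Pi)\mathcal H$. So Lemma 4.5 shows that $y_n\to0$ weakly. Passing to the limit in (10), between vectors of $\mathcal H_{\rm fin}$, gives $TB_i=0$ on $\mathcal H_{\rm fin}$.

Thus the isotypic components of a vector in $T^*\mathcal H^{\mathfrak m}$ are $U_q(\mathfrak m)$-invariant and are killed by the $B_i^*$, $i\in I_k$. By (K1) they are $\{k\}$-spherical.

3) Put $N=U_q(\mathfrak l_{\{k\}})v_{\mu_k}$, and let $v'$ be its lowest weight vector. It has the extremal weight $s_k\mu_k\in\mathfrak a^*$, so it is $U_q(\mathfrak m)$-invariant. It is also killed by every $E_j$ with $j\notin X\cup I_k$. Hence it is $J$-highest. By Lemma 4.3 we can define
$$\bar x=c_{v',w_{\mu_k}}/\langle v',w_{\mu_k}\rangle .$$
This element commutes with $U_q(\mathfrak m)$.

Let $\zeta,\zeta'\in\mathcal H_{\rm fin}$ be $\{k\}$-spherical. Then the vector $\theta(\zeta)\in V_{\mu_k}$ in (7) is $\{k\}$-spherical. By Lemma 2.3, its projection to $N$ is a multiple of the projection of $w_{\mu_k}$. Therefore $\langle\zeta',(\bar x-x_{\mu_k})\zeta\rangle=0$. By continuity this holds for all $\{k\}$-spherical vectors.

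Parts 1 and 2 now give $(\bar x-x_{\mu_k})TT^*=0$ on $\mathcal H^{\mathfrak m}$, and hence $T\bar x=Tx_{\mu_k}$ there.

Both $\bar xx_{\mu_k}$ and $x_{\nu_k}$ have the form $c_{\xi,w}$, where $w$ is spherical, $\xi$ is $J$-highest of weight $\nu_k$, and $\langle\xi,w\rangle=1$. Applying Lemma 2.3 in the direct sum of the two modules shows that their difference lies in $\mathcal I_J$. So $Tx_{\nu_k}=T\bar xx_{\mu_k}=Tx_{2\mu_k}$ on $\mathcal H^{\mathfrak m}$. ∎

**5.2. Theorem** (Howe–Moore property). *Suppose that $\mathcal H$ has no one-dimensional subrepresentation spanned by a spherical vector. Then for all $\zeta,\zeta'\in\mathcal H^{\mathfrak m}$,*
$$\langle\zeta',x_\lambda\zeta\rangle\to0\qquad\text{as $\lambda$ leaves every finite subset of }\Lambda_+ .$$

*Proof.* We may assume that $\mathcal H$ is separable. Every sequence leaving the finite subsets of $\Lambda_+$ has a subsequence $\kappa+\lambda_n$, where $\kappa\in\Lambda_+$ is fixed and $\lambda_n\to\infty$ along some $J$. We may also assume that $x_{\lambda_n}$ has a weak limit $T$. It suffices to prove that $T$ vanishes on $\mathcal H^{\mathfrak m}$.

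Suppose that $J\ne\emptyset$. The restricted Dynkin diagram is connected, so some $k\notin J$ has a neighbour in $J$. Fix an integer $t\ge1$. Then $\lambda_n-2t\mu_k\to\infty$ along $J$. Every weak limit point $T'$ of $x_{\lambda_n-2t\mu_k}$ satisfies
$$T'x_{\nu_k}^t=T'x_{2\mu_k}^t=T\quad\text{on }\mathcal H^{\mathfrak m},$$
by Lemma 5.1. Hence $x_{\lambda_n-t\delta_k}\to T$ weakly on $\mathcal H^{\mathfrak m}$.

The weak operator topology is metrisable on bounded sets. So the same convergence holds with $t=t_n$, provided that $t_n$ tends to infinity slowly enough. We may also arrange that $\lambda_n-t_n\delta_k\to\infty$ along the smaller set obtained from $J$ by deleting the neighbours of $k$. After passing to a subsequence, we have decreased $J$ without changing $T$ on $\mathcal H^{\mathfrak m}$. Repeating this step, we reach $J=\emptyset$.

Let $\mathcal H_0$ be the closure of $T^*\mathcal H^{\mathfrak m}$. By Lemma 5.1, it consists of spherical vectors, is killed by $\mathcal I_\emptyset$, and is stable under all $x_\lambda$ and $x_\lambda^*$. The weights of spherical vectors lie in $\Lambda$. So restriction to $U_q(\mathfrak l_\emptyset)$ identifies $\mathcal B/\mathcal I_\emptyset$ with $\mathbb C[\Lambda]$, sending $x_\lambda$ to $e^\lambda$ and $x_\lambda^*$ to $e^{-\lambda}$. Thus $\mathcal H_0$ is a subrepresentation.

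By part 3 of Lemma 5.1, each $e^{\delta_k}$ acts trivially on $\mathcal H_0$. The $\delta_k$ generate a subgroup of finite index in $\Lambda$. So $\mathcal H_0$ is a sum of one-dimensional representations, and the hypothesis forces $\mathcal H_0=0$. ∎

## 6. Property (T)

By (8) and Proposition 4.4, the unital $C^*$-algebra $pC_q^*(G)p$ is commutative. Let $\Sigma$ be its spectrum. We regard $\varphi\in\Sigma$ as the function $\varphi(\lambda)=\varphi(\Phi_\lambda)$ on $\Lambda_+$. Each $\varphi(\lambda)$ is a fixed polynomial in $\varphi(\mu_1),\dots,\varphi(\mu_r)$. The trivial representation gives the constant function $\mathbf 1$.

**6.1. Theorem.** *Let $\mathfrak g_0$ be a simple real Lie algebra of real rank $r\ge2$, and let $0<q<1$. Then $\mathbf 1$ is an isolated point of $\Sigma$. The algebra $C_q^*(G)$ contains a projection that acts, in every unitary representation, as the projection onto the largest trivial subrepresentation. In particular, $C_q^*(G)$ has property (T).*

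*Proof.* Suppose that $\varphi_n\to\mathbf 1$ in $\Sigma$ with $\varphi_n\ne\mathbf 1$. Put $\epsilon_n=\max_k|\varphi_n(\mu_k)-1|$. After passing to a subsequence, $(\varphi_n-\mathbf 1)/\epsilon_n$ converges pointwise to a function $\psi\ne0$. Since the $\varphi_n$ are characters,
$$\sum_\kappa m_{\beta\lambda}^\kappa\psi(\kappa)=\psi(\beta)+\psi(\lambda). \tag{11}$$

*Step 1: a representation without spherical vectors.* Let $\zeta_n$ be the cyclic vector of the state $\varphi_n(p\,\cdot\,p)$ on $C_q^*(G)$. Define $\Psi(b)=\varepsilon(b)\psi(\lambda)$ for $b\in\mathcal B_\lambda$, and extend linearly. By (8),
$$\epsilon_n^{-1}\langle b\zeta_n,b'\zeta_n\rangle\to\Psi(b^*b')\qquad(b,b'\in\mathcal B^+).$$
So $\Psi(b^*b')$ is an invariant positive semidefinite form on the $\mathcal D$-module $\mathcal B^+$. Let $\eta\colon\mathcal B^+\to\mathcal H$ be the map to the resulting unitary representation. For $b\in\mathcal B^+$ we have $\varphi_n(pbp)=O(\epsilon_n)$, and therefore
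$$\|p\,\eta(b)\|^2=\lim_n\epsilon_n^{-1}|\varphi_n(pbp)|^2=0 .$$
Thus $\mathcal H$ has no nonzero spherical vector.

*Step 2: $\psi$ is asymptotically affine.* For $\beta,\beta'\in\Lambda_+$, the vectors $\eta(x_\beta^*-1)$ and $\eta(x_{\beta'}-1)$ lie in $\mathcal H^{\mathfrak m}$, and
$$\langle\eta(x_\beta^*-1),\,x_\lambda\eta(x_{\beta'}-1)\rangle=\psi(\lambda+\beta+\beta')-\psi(\lambda+\beta)-\psi(\lambda+\beta')+\psi(\lambda).$$
By Theorem 5.2, these second differences tend to zero at infinity in $\Lambda_+$, including along the walls.

Define linear forms $\ell_\lambda\colon\mathfrak a^*\to\mathbb C$ by $\ell_\lambda(\mu_k)=\psi(\lambda+\mu_k)-\psi(\lambda)$. Fix $\gamma\in\Lambda$. If $\lambda$ and $\lambda+\gamma$ lie in $\Lambda_+$, they are joined in $\Lambda_+$ by a path of bounded length with steps $\pm\mu_k$. Hence, as such $\lambda$ go to infinity,
$$\ell_{\lambda+\gamma}-\ell_\lambda\to0,\qquad\psi(\lambda+\gamma)-\psi(\lambda)-\ell_\lambda(\gamma)\to0. \tag{12}$$
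Put $d(\beta,\lambda)=\sum_\kappa m_{\beta\lambda}^\kappa(\kappa-\lambda)$. In this sum, $\kappa-\lambda$ ranges over weights of $V_\beta$. So (11) and (12) give, for each fixed $\beta$,
$$\ell_\lambda\big(d(\beta,\lambda)\big)\to\psi(\beta). \tag{13}$$

*Step 3: the interior of the chamber.* Let $\lambda\to\infty$ along $\emptyset$. Then $d(\beta,\lambda)\to d(\beta)$ by Proposition 4.2. The $d(\beta)$ span $\mathfrak a^*$ by Proposition 4.4. So (13) implies that $\ell_\lambda$ converges to a linear form $\ell$, and that
$$\ell(d(\beta))=\psi(\beta)\qquad\text{for all }\beta\in\Lambda_+. \tag{14}$$

*Step 4: the walls.* Fix $k$. Since $r\ge2$, there is a sequence $\lambda_n\to\infty$ along $\{k\}$. By (12), $\ell_{\lambda_n+t_n\mu_k}-\ell_{\lambda_n}\to0$ if $t_n$ tends to infinity slowly enough. Step 3 then gives $\ell_{\lambda_n}\to\ell$.

Now Proposition 4.2 and (13) yield $\ell(d^{\{k\}}(\mu_k))=\psi(\mu_k)$. Comparing with (14) and using part 3 of Proposition 4.4, we get $\ell(\bar\alpha_k)=0$. This holds for every $k$, so $\ell=0$. By (14), $\psi=0$, a contradiction. Thus $\mathbf 1$ is isolated.

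*Step 5: the projection.* Let $e\in pC_q^*(G)p$ be the characteristic function of $\{\mathbf 1\}$. A unit vector $\zeta$ in the range of $e$ is spherical, and $\langle\zeta,b\zeta\rangle=\varepsilon(b)$ for all $b\in\mathcal B$ by (8). Hence $\|(b-\varepsilon(b))\zeta\|=0$, so $\zeta$ spans a trivial subrepresentation. Conversely, $e$ acts as $1$ in the trivial representation. Therefore $e$ is central, $eC_q^*(G)=\mathbb Ce$, and the trivial representation is isolated. ∎

The theorem has a consequence for the compact quantum symmetric space itself. An equivariant linear map $\mathcal B\to\mathcal B$ acts on each $\mathcal B_\lambda$ by a scalar $\varphi(\lambda)$. We call it *Markov* if it is unital and positive in the enveloping $C^*$-algebra of $\mathcal B$.

**6.2. Corollary.** *If $r\ge2$, there is a constant $C$ such that every equivariant Markov map satisfies*
$$\sup_{\lambda\in\Lambda_+}|1-\varphi(\lambda)|\le C\sum_k|1-\varphi(\mu_k)| .$$
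*In particular, the generator of a pointwise continuous equivariant Markov semigroup on $\mathcal B$ has bounded eigenvalues.*

*Proof.* Composing the map with $\varepsilon$ gives a state $\omega$ on $\mathcal B$. Extend it to $\mathcal D$ by $\omega(g)=\omega(g\cdot1)$. By (3), $\omega(yg)=\omega(gy)=\varepsilon(y)\omega(g)$ for $y\in U_q(\mathfrak k)$. So the form $\omega(b^*b')$ on $\mathcal B$ is invariant. In the resulting representation, $1$ is a unit spherical vector. Hence $\varphi(\lambda)=\int_\Sigma\chi(\lambda)\,d\nu(\chi)$ for a probability measure $\nu$.

We have $|\chi(\lambda)|\le1$, so the left side of the claimed inequality is at most $2\nu(\Sigma\setminus\{\mathbf 1\})$. On the compact set $\Sigma\setminus\{\mathbf 1\}$, the continuous function $\sum_k\operatorname{Re}(1-\chi(\mu_k))$ has a positive lower bound. This proves the inequality. For a semigroup, differentiate it at time zero. ∎

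**6.3. Remark.** When $\mathfrak g_0$ is complex, $C_q^*(G)$ is the $C^*$-algebra of the Drinfeld double [DC]. So Theorem 6.1 contains the property (T) theorem of [A1, A2].

Two questions are not settled here. Step 4 needs an unbounded wall, so it does not decide the rank one cases $\mathfrak{sp}(n,1)$ and $\mathfrak f_{4(-20)}$, which have property (T) classically. Also, Hermitian pairs admit further, nonstandard coideals, and we have treated only the standard ones.

## 7. An explicit Dirac inequality for $\mathfrak{sl}_3(\mathbb R)$

For $\mathfrak g_0=\mathfrak{sl}_3(\mathbb R)$ we can take $B_i=E_i-E_i^*$, and the $\mu_k$ are twice the fundamental weights. Put $Z=\Phi_{\mu_1}$, so that $Z^*=\Phi_{\mu_2}$ by (8). Let $y\in\mathcal B_{\mu_1}$ be the element defined in A.1. For $|\vartheta|=1$ consider
$$D_\vartheta=(qy+\vartheta y^*)\,p\ \in\ C_q^*(G).$$
The commutative algebra $pC_q^*(G)p$ now takes over the role that the centre plays in [KP].

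**7.1. Theorem.** *We have*
$$D_\vartheta^*D_\vartheta=\frac{2}{[5]}\Big(p-ZZ^*+[2]\operatorname{Re}\big(\bar\vartheta(Z^2-Z^*)\big)\Big).$$
*Consequently, for every $\varphi\in\Sigma$, the number $z=\varphi(\mu_1)$ satisfies*
$$z^3=1\qquad\text{or}\qquad|z|\le\frac1{q+q^{-1}-1}.$$

*Proof.* The formula follows from (15) and (16) below. Positivity for all $\vartheta$ gives
$$[2]\,|z^2-\bar z|\le1-|z|^2 .$$
If $|z|=1$, this means that $z^3=1$. Otherwise use $|z^2-\bar z|\ge|z|(1-|z|)$ and divide by $1-|z|$. ∎

**7.2. Remark.** The gap $1-([2]-1)^{-1}$ has the same value as the Kazhdan constant found in [VV, Proposition 4.1] for $\operatorname{Rep}SU_q(3)$.

## Appendix A

### A.1. The module $V_{\mu_1}$ for $U_q(\mathfrak{sl}_3)$

Let $e_1,e_2,e_3$ be an orthonormal weight basis of the vector representation, with $E_ie_{i+1}=q^{1/2}e_i$. The submodule $V_{\mu_1}$ of its tensor square has the orthonormal basis
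$$\xi_{ii}=e_i\otimes e_i,\qquad\xi_{ij}=(1+q^2)^{-1/2}(e_i\otimes e_j+q\,e_j\otimes e_i)\quad(i<j).$$
Its quantum dimension is $d=[5]+1$. Its spherical vector is
$$w=w_{\mu_1}=[3]^{-1/2}(q^{-1}\xi_{11}+\xi_{22}+q\,\xi_{33}).$$
Thus $\langle w,K_{2\rho}w\rangle=1$ and $a_{\mu_1}=q^{-2}/[3]$. The diagram symmetry gives $a_{\mu_2}=a_{\mu_1}$. We set $y=c_{\xi_{12},w}$, so that $\varepsilon(y)=0$.

### A.2. The products $y^*y$ and $yy^*$

Let $h$ be the Haar state. For unit vectors $\xi,v\in V_{\mu_1}$, the orthogonality relations read
$$h(c_{\xi,v}^*c_{\xi,v})=\langle\xi,K_{2\rho}^{-1}\xi\rangle/d,\qquad h(c_{\xi,v}c_{\xi,v}^*)=\langle v,K_{2\rho}v\rangle/d .$$
Hence $q^2h(y^*y)=h(yy^*)=h(z_{\mu_1}z_{\mu_1}^*)=1/d$.

All three products lie in $\mathcal B_{\mu_1+\mu_2}\oplus\mathbb C$. Put $\Phi=\Phi_{\mu_1+\mu_2}$. On that space, (8) gives $pbp=\varepsilon(b)\Phi+h(b)(p-\Phi)$. In particular $p-ZZ^*=\frac{[5]}d(p-\Phi)$, and so
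$$q^2\,py^*yp=pyy^*p=\frac{p-ZZ^*}{[5]}. \tag{15}$$

### A.3. The product $y^2$

The summands of $V_{\mu_1}\otimes V_{\mu_1}$ with spherical vectors are $V_{2\mu_1}$ and $V_{\mu_2}$. The second has the unit highest weight vector
$$s=[3]^{-1/2}\big(q\,\xi_{11}\otimes\xi_{22}-\xi_{12}\otimes\xi_{12}+q^{-1}\xi_{22}\otimes\xi_{11}\big).$$
This is the invariant tensor of the three-dimensional $U_q(\mathfrak{sl}_2)$-module, which also enters the Clifford relations of [KP]. We have $\langle s,w\otimes w\rangle=q^{-1}[2][3]^{-3/2}$. It follows that
$$\|Q_{\mu_2}(w\otimes w)\|^2=\frac{[2]^2}{[3]^2},\qquad\langle\xi_{12}\otimes\xi_{12},\,Q_{\mu_2}(w\otimes w)\rangle=-\frac{q^{-1}[2]}{[3]^2}.$$
Using (8) and $[3]^2-[2]^2=[5]$, we obtain
$$Z^2-Z^*=\frac{[5]}{[3]^2}(\Phi_{2\mu_1}-Z^*),\qquad q\,py^2p=\frac{[2]}{[3]^2}(\Phi_{2\mu_1}-Z^*)=\frac{[2]}{[5]}(Z^2-Z^*). \tag{16}$$
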